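\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\def\RR{\mathbb{R}}
\def\cH{\mathcal{H}}
\def\cK{\mathcal{K}}
\def\cB{\mathcal{B}}
\def\cA{\mathcal{A}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\sing{\Sigma_{\mathrm{sing}}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\re}{Re}

\title{Shortest Nash Decompositions of Smooth Metrics\\ via Real Projective Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Nash showed that a Riemannian metric in dimension $n$ is locally a sum of $n(n+1)/2$ primitive metrics $a^2\,dy\otimes dy$, and Gromov asked how short such a decomposition can be. We solve the local problem for smooth metrics in every dimension $n\ge5$: the optimal number of terms is $\lceil n(n+1)/4\rceil$. For $n=2,3$ the same formula expresses the existence of orthogonal coordinates.

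At this length the problem is a determined nonlinear system with singular real characteristics. The proof combines a study of the real tangent hyperplanes of an explicit characteristic hypersurface with an iteration that converges in $C^\infty$, in which errors are corrected by quadratic interactions of high-frequency waves.
\end{abstract}

\section{Introduction}

A count of arbitrary functions often predicts a normal form for a geometric structure. For analytic data the Cartan--K\"ahler theorem can turn the prediction into a theorem. For smooth data one has to solve a system of partial differential equations that may have no classical type. This paper treats the following instance, for a smooth Riemannian $n$-manifold $(M,g)$:
\begin{equation}\label{dagger}
\begin{aligned}
&\text{Find smooth functions } a_i,\,y_i \text{ near a given point of } M \text{ with}\\
&\qquad g=\sum_{i=1}^N a_i^2\,dy_i\otimes dy_i .
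\end{aligned}\tag{$\dagger$}
\end{equation}
The summands are called \textit{primitive metrics}. Let $N(n)$ be the least $N$ for which \eqref{dagger} can be solved for every metric at every point.

Nash \cite{Nash54} introduced these decompositions in his work on $C^1$ isometric embeddings. His construction takes the $y_i$ to be linear in a chart and gives $N(n)\le s$, where
\[
s:=\frac{n(n+1)}2 .
\]
At the other extreme, a solution with $N=n$ is a system of orthogonal coordinates. Isothermal coordinates give $N(2)=2$, and the theorem of DeTurck and Yang \cite{DY} gives $N(3)=3$. From dimension four on, orthogonal coordinates need not exist; Gauduchon and Moroianu \cite{GM} ruled them out on $\mathbb{CP}^k$ for $k\ge2$. The question of the shortest decomposition was raised by Gromov \cite[Section 3.8, Question 60]{Gromov}. For $n\ge5$ we know of no published upper bound for $N(n)$ below Nash's.

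Each primitive metric involves two functions, while $g$ has $s$ components. Our result is that this count gives the exact answer.

\begin{theo}\label{main}
For every $n\ge5$,
\[
N(n)=\Big\lceil \frac{n(n+1)}4\Big\rceil .
\]
With this number of terms, \eqref{dagger} has a solution in which all $a_i$ are positive.
\end{theo}

\begin{table}[h]
\centering
\begin{tabular}{c|ccccccccc}
$n$&2&3&4&5&6&7&8&$\cdots$&16\\ \hline
$s$&3&6&10&15&21&28&36&$\cdots$&136\\
$N(n)$&2&3&?&8&11&14&18&$\cdots$&68
\end{tabular}
\caption{Nash's length and the optimal length.}
\end{table}

The map $(y_1,\dots,y_N)$ is an immersion. Thus $\lceil n(n+1)/4\rceil$ is also the least $N$ such that every smooth Riemannian $n$-manifold is locally a submanifold of an $N$-manifold with orthogonal coordinates.

\begin{rema}
The theorem is local, and our proof does not cover $n=4$. In that dimension, the lower bound and the case $n=5$, applied to $M\times\RR$, give only $5\le N(4)\le8$.
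\end{rema}

\subsection{The linearized problem: A review}

Write $b_i=a_i^2$ and $F(y,b)=\sum b_i\,dy_i\otimes dy_i$. The derivative of $F$ in the direction $w=(\dot y,\dot b)$ is
\begin{equation}\label{linearization}
\begin{gathered}
F'(y,b)w=2\Sym\nabla v(w)+H(w),\\
v(w):=\sum \dot y_i b_i\,dy_i,\qquad
H(w):=\sum \dot b_i\,dy_i\otimes dy_i-2\sum\dot y_i\Sym\nabla(b_i\,dy_i).
\end{gathered}
\end{equation}
Errors in the space $\cH=H(\ker v)$ can be removed by linear algebra. On a complement $L$ of $\cH$ one must invert the operator $\Pi_L\Sym\nabla$, where $\Pi_L$ is the projection onto $L$.

Su and Zhang \cite{SZ} used this operator, with $L^\perp$ spanned by rank-one matrices, to shorten decompositions with constant directions modulo a symmetric gradient. We use subspaces of the same kind. Their solution is elliptic, which by Adams, Lax and Phillips \cite{ALP} confines $\dim L$ to a Radon--Hurwitz bound of order $\log n$. Theorem \ref{main} requires $\dim L\ge n-1$, and we work with $\dim L=n$.

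The same $n\times n$ operator governs isometric embeddings into $\RR^s$. For $n=3,4$ it was treated under nondegeneracy assumptions by hyperbolic and real principal type methods \cite{BGY,GY,NM}. In higher dimensions singular characteristics appear \cite{BGY,HK}. The recent preprints \cite{Wang,Long} address the smooth local embedding problem. An embedding into $\RR^s$ gives \eqref{dagger} with $s$ terms, so it does not shorten Nash's decomposition. We use no result from these two preprints. We have not compared their proofs with ours, and claim no priority for analytic devices that they may share.

\subsection{Main ideas of the proof}

We never invert the linearized operator. An approximate solution of $F'w=0$ that oscillates along a characteristic covector $\xi$ changes $F$, at second order, by a multiple of $\xi\otimes\xi$. Its amplitude is transported along rays, so this change contains only frequencies $\zeta$ tangent to the characteristic hypersurface $\Sigma$ at $\xi$. To correct every error in this way we need two properties:
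\begin{enumerate}
\item Through every $\zeta$ pass enough real tangent hyperplanes of $\Sigma$ to span the cokernel of the symbol at $\zeta$.
\item Sums and differences of the frequencies of our waves avoid the singular set of $\Sigma$, so that cross terms can be removed by geometric optics.
\end{enumerate}
Section \ref{sec-algebra} constructs a space $\cH$ with both properties.

An error of size $\rho$ and frequency $\lambda$ requires about $\lambda$ waves, with frequencies more than $\lambda$ apart. The singular set of $\Sigma$ has codimension three, which lets us spread these frequencies over three-dimensional pieces of $\Sigma$. They then need only be slightly larger than $\lambda^{4/3}$, while the new error has size about $\rho^{3/2}$. The iteration converges in $C^\infty$ because $4/3<3/2$.

Several ingredients have a history. Smoothing between stages goes back to Nash \cite{Nash56}. Reserving a deficit for the next stage is standard in convex integration \cite{Nash54,CDS}, and repeated adjustment of amplitudes within one stage is due to K\"all\'en \cite{Kallen}. Linearizing about an auxiliary oscillation resembles Coron's return method \cite{Coron}.

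\section{Preliminaries}

\subsection{Parameters and smoothing}

We write $B_r$ for the closed ball of radius $r$ about the origin, $\|\cdot\|_k$ for the $C^k$ norm, and $\xi\odot v=\frac12(\xi\otimes v+v\otimes\xi)$. Fix a real even smooth function $\chi$, supported in $B_2$ and equal to $1$ on $B_1$. Put $\chi_r=\chi(\cdot/r)$, and let $S_\kappa$ be the Fourier multiplier with symbol $\chi_\kappa$. Let $f\mapsto f^e$ be an extension operator from $B_1$ to functions supported in $B_2$, bounded on $L^2$ and on every $C^k$ \cite{Seeley}.

The letter $D$ denotes an exponent that depends only on $n$ and may increase from line to line. After it we choose, in this order, large integers $D_*$ and $k_*$, a small $\eta>0$, a large integer $m$, and a large number $\lambda$. We set
\begin{equation}\label{parameters}
\nu=\lambda^{1/4},\qquad \mu=\lambda^{1.4},\qquad \ell=\lambda^{-0.35},\qquad \delta=10^{-5}/m .
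\end{equation}
We use three conventions.
\begin{itemize}
\item $f=O_\kappa(A)$ means $\|f\|_k\le C_kA\kappa^k$ for all $k\ge0$. The constants may depend on all the parameters except $\lambda$.
\item $f=O(\eta)$ means that $f$ and its derivatives up to a fixed order are bounded by $C\eta$, with $C$ independent of $\eta,m,\lambda$. This order can be made as large as needed by the choice of $k_*$.
\item A quantity is \textit{negligible} if it can be made $O(\lambda^{-M})$ for any prescribed $M$.
\end{itemize}

\begin{lemm}[smoothing lemma]\label{smoothing}
Let $f=O_\kappa(\lambda^M)$ on $B_1$, with $M$ fixed and $1\le\kappa\le\lambda^2$. For $\kappa'\ge\kappa\lambda^\delta$, the function $(1-S_{\kappa'})f^e$ is negligible in every Sobolev norm. If also $\|f\|_{L^2}\le A$ with $A\ge\lambda^{-M}$, then $f=O_{\kappa\lambda^\delta}(\lambda^DA)$.
\end{lemm}
\begin{proof}
Each integration by parts in the Fourier transform of $f^e$ at $\omega$ gains a factor $\kappa/|\omega|$. This gives the first claim. For the second, apply Bernstein's inequality to $S_{\kappa\lambda^\delta}f^e$.
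\end{proof}

A family of functions is \textbf{$j$-tame} if $\|f\|_k\le C_k\nu^{(k-j)_+}$ for all $k$. For $j\ge1$ this property is preserved by products, by compositions, by inversion of maps with uniformly invertible differential, and by solving ordinary differential equations over a bounded time. Indeed, in the chain rule
\[
(r-j)_++\sum_{i=1}^r(k_i-j)_+\le(k-j)_+\qquad\text{if }k_1+\dots+k_r=k,\ k_i\ge1,
\]
and the last two cases follow by induction on $k$ and Gronwall's inequality. All our phases and transport equations are solved by characteristics, so they are tame. Below, \textit{tame} means $j$-tame for a fixed $j$, which is as large as needed when $k_*$ is large.

\subsection{Oscillatory integrals and random matrices}

A symbol of order $r$ satisfies $|\partial_{x,x^*}^\alpha\partial_\zeta^\beta c|\le C(1+|\zeta|)^{r-|\beta|}$ up to a fixed large order. It is $O(\eta)$ if these bounds carry a factor $\eta$.

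\begin{lemm}\label{kuranishi}
Let $\psi(x,\zeta)-x\cdot\zeta$ be a real $O(\eta)$ symbol of order one. Let $c(x,x^*,\zeta)$ and $c_0(x,x^*,\zeta)$ be symbols of order zero, supported in a fixed ball in $(x,x^*)$, with $c-c_0=O(\eta)$. Then the operators with kernels
\[
\int e^{i\psi(x,\zeta)-i\psi(x^*,\zeta)}c\,d\zeta
\qquad\text{and}\qquad
\int e^{i(x-x^*)\cdot\zeta}c_0\,d\zeta
\]
are uniformly bounded on $L^2$. Their difference $K$ satisfies
\begin{equation}\label{small}
\|K\|+\max_j\|[\partial_j,K]\|\le C\eta .
\end{equation}
\end{lemm}
\begin{proof}
Following Kuranishi, write $\psi(x,\zeta)-\psi(x^*,\zeta)=(x-x^*)\cdot\Xi$, where $\Xi-\zeta$ is an $O(\eta)$ symbol of order one. With $\Xi$ as the variable of integration, the first kernel takes the form of the second, with amplitude $c_0+O(\eta)$. Commuting with $\partial_j$ applies $\partial_{x_j}+\partial_{x^*_j}$ to the amplitude. The claim follows from the $L^2$ bound for pseudodifferential operators of order zero, which involves finitely many seminorms \cite[Section 18.1]{Hormander}.
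\end{proof}

\begin{theo}[Tropp {\cite[Theorem 1.6]{Tropp}}]\label{bernstein}
Let $X_j$ be finitely many independent random $d\times d$ matrices with mean zero. Suppose that $\|X_j\|\le R$, and that $\sum\mathbb{E}X_jX_j^*$ and $\sum\mathbb{E}X_j^*X_j$ have norm at most $\sigma^2$. Then
\[
\mathbb{P}\Big(\Big\|\sum X_j\Big\|\ge t\Big)\le 2d\exp\Big(-\frac{t^2/2}{\sigma^2+Rt/3}\Big).
\]
\end{theo}

\section{The characteristic hypersurface in real projective space}\label{sec-algebra}

From now on $n\ge5$, $N=\lceil s/2\rceil$ and $N'=s-N$. Note that $N'\ge n$ and $N-n\ge3$.

\subsection{A subspace spanned by rank-one matrices}

Let $\gamma=(\gamma_0,1,\dots,1)\in\RR^{n+1}$, with $\gamma_0=1$ for odd $n$ and $\gamma_0=2$ for even $n$. Define
\begin{gather*}
V=\Big\{\xi\in\RR^{n+1}:\ \sum_{i=0}^n\gamma_i\xi_i=0\Big\},\qquad
\cK=\{\varepsilon\in V\cap\{\pm1\}^{n+1}:\ \varepsilon_0=1\},\\
\cH=\{T\in\Sym^2V:\ T_{00}=T_{11}=\dots=T_{nn}\}.
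\end{gather*}
Every $\varepsilon\in\cK$ has at least three coordinates of each sign. Permutations of $1,\dots,n$ act transitively on $\cK$.

\begin{prop}\label{basis}
The space $\cH$ has codimension $n$. It has a basis $\varepsilon^j\otimes\varepsilon^j$, $1\le j\le s-n$, with $\varepsilon^j\in\cK$, such that $\varepsilon^1,\dots,\varepsilon^{N'}$ span $V$ and lie on the quadric $(\xi_1+\xi_2)(\xi_1+\xi_3)=0$.
\end{prop}
\begin{proof}
The $n+1$ quadratic forms $\xi_i^2$ are linearly independent on $V$. Hence the codimension is $n$, and the annihilator of $\cH$ consists of the forms
\begin{equation}\label{annihilator}
\sum d_i\xi_i^2,\qquad \sum d_i=0 .
\end{equation}
Consider a quadratic form that vanishes on $\cK$. Modulo the $\xi_i^2$ it equals $\sum_{1\le i<j}c_{ij}\xi_i\xi_j$, and this sum is constant on $\cK$. For distinct $i,j,k,l\ge1$ take $\varepsilon\in\cK$ with $\varepsilon_i\ne\varepsilon_j$ and $\varepsilon_k\ne\varepsilon_l$. The alternating sum over the transpositions $(ij)$ and $(kl)$ gives $c_{ik}-c_{il}-c_{jk}+c_{jl}=0$. Thus $c_{ij}=\alpha_i+\alpha_j$, and modulo squares the form is $-\gamma_0\xi_0\sum\alpha_i\xi_i$. A single transposition now shows that the $\alpha_i$ are equal. The form is therefore of type \eqref{annihilator}, so the tensors $\varepsilon\otimes\varepsilon$ span $\cH$.

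Let $\cK'\subset\cK$ be the set where $\varepsilon_1,\varepsilon_2,\varepsilon_3$ are not all equal; it lies on the stated quadric. For a uniformly random $\varepsilon\in\cK$ and $1\le i<j$,
\[
\mathbb{E}\,\varepsilon_i\varepsilon_j=\frac{\gamma_0^2-n}{n(n-1)}<0 .
\]
Hence $\mathbb{P}(\varepsilon_i\ne\varepsilon_j)>\frac12$ and $\mathbb{P}(\varepsilon\notin\cK')<\frac14$. So some $\varepsilon$ with $\varepsilon_i\ne\varepsilon_j$ lies in $\cK'$ together with its transpose by $(ij)$. Taking differences shows that $\cK'$ spans $V$.

Finally, apply a random permutation to a basis of $\cH$ consisting of tensors $\varepsilon\otimes\varepsilon$. Some resulting basis has at least $\frac34\binom n2\ge N'$ members from $\cK'$. We can therefore choose a basis of $V$ in $\cK'$, extend it within $\cK'$ to $N'$ vectors with independent squares, and complete it within $\cK$.
\end{proof}

We identify $V$ with the covectors on $\RR^n$ so that $\sum_{j\le N'}\varepsilon^j\otimes\varepsilon^j$ is the Euclidean metric $I$. Let $\cH_1$ be the span of these $N'$ tensors, and let $L=\cH^\perp$. Set
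\[
P_0=2\Pi_L\Sym\nabla,\qquad P_0(\xi)v=2\Pi_L(\xi\odot v).
\]
Taking the diagonal identifies $L$ with $\RR^{n+1}/\RR\mathbf 1$. So, in suitable bases, $\det P_0(\xi)$ is the determinant of $(v,t)\mapsto((\xi_iv_i-t)_i,\gamma\cdot v)$ on $\RR^{n+2}$, namely
\[
p_0(\xi)=\sum_{i=0}^n\gamma_i\prod_{j\ne i}\xi_j .
\]
Let $\Sigma=\{p_0=0\}$ and $\sing=\{\nabla p_0=0\}\subset\Sigma$, both in $V$.

\begin{prop}\label{singular}
If $\xi\in\sing$, then three coordinates of $\xi$ vanish, or $\xi\in\RR\varepsilon$ for some $\varepsilon\in\cK$.
\end{prop}
\begin{proof}
If exactly one coordinate vanishes, then $p_0\ne0$. If exactly two vanish, the gradient of $p_0$ in $\RR^{n+1}$ is nonzero and supported on those two coordinates, so it is not a multiple of $\gamma$. If none vanishes, $\Sigma$ is given locally by $\sum\gamma_i/\xi_i=0$. The vector $(\gamma_i/\xi_i^2)_i$ is a multiple of $\gamma$ only when all $|\xi_i|$ agree.
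\end{proof}

\subsection{Tangent hyperplanes through a given point}

In this subsection, products and inverses of vectors are taken coordinatewise.

\begin{defi}
A point $\xi\in\Sigma$ is \textbf{admissible} if no coordinate vanishes, no $n-2$ of the numbers $|\xi_i|$ are equal, and $\xi\odot\xi^{-1}\notin\cH_1$.
\end{defi}

Admissibility is an open condition on $\Sigma$. At an admissible point $\Sigma$ is smooth and $\ker P_0(\xi)=\RR\xi^{-1}$. A vector $\zeta\in V$ is tangent to $\Sigma$ at $\xi$ exactly when
\[
f_\zeta(\xi):=\sum\gamma_i\zeta_i/\xi_i^2=0 .
\]
We identify the functionals on $L$ with the vectors $d$ in \eqref{annihilator}. Such a $d$ annihilates the range of $P_0(\zeta)$ exactly when $d\zeta\in\RR\gamma$.

\begin{prop}\label{tangent}
Let $\zeta\in V\setminus\{0\}$, and let $d\ne0$ annihilate the range of $P_0(\zeta)$. Then there is an admissible $\xi$ with
\[
f_\zeta(\xi)=0,\qquad df_\zeta|_{T_\xi\Sigma}\ne0,\qquad \sum d_i\xi_i^2\ne0 .
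\]
\end{prop}
\begin{proof}
\textbf{Case 1: $d$ and $\gamma\zeta$ are independent.} Any three distinct elements of $\cK$ are linearly independent, because a relation $\varepsilon=\alpha\varepsilon'+\beta\varepsilon''$ forces $|\alpha+\beta|=|\alpha-\beta|=1$. Since $N-n\ge3$, we can pick $\varepsilon=\varepsilon^j$ with $j>N'$ such that $\gamma\varepsilon,\gamma\zeta,d$ are independent.

The vector $\mathbf 1$ is null for the form $\mathfrak q(z)=\sum\gamma_i\varepsilon_iz_i^2$. Hence $\mathfrak q$ descends to a nondegenerate form on $Y=(\gamma\varepsilon)^\perp/\RR\mathbf 1$, with at least two positive and two negative squares. It is thus indefinite on the hyperplane $Y'=\{\gamma\zeta\cdot z=0\}$, on which $d$ is a nonzero functional. The regular points of the null cone of $\mathfrak q|_{Y'}$ span $Y'$, and they form a manifold of dimension $n-3\ge2$.

The vectors with $n-2$ equal coordinates form finitely many planes in $Y$. Each is a hyperplane in a coordinate $\RR^3$, so $\mathfrak q$ vanishes on at most two of its lines. We can therefore choose a regular null point $z^0\in Y'$ outside these planes, with $d\cdot z^0\ne0$.

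Put $\xi_i=\varepsilon_ie^{tz_i}$. The conditions $\xi\in\Sigma$ and $f_\zeta(\xi)=0$ become
\[
t^{-1}\sum\gamma_i\varepsilon_i\sinh(tz_i)=t^{-2}\sum\gamma_i\varepsilon_i\cosh(tz_i)=t^{-1}\sum\gamma_i\zeta_ie^{-2tz_i}=0 .
\]
These functions extend smoothly to $t=0$, where they equal $\gamma\varepsilon\cdot z$, $\frac12\mathfrak q(z)$ and $-2\gamma\zeta\cdot z$. They vanish at $z^0$ and have independent differentials there. The implicit function theorem gives solutions $z(t)\to z^0$ with the same independence. For small $t\ne0$ we have $\sum d_i\xi_i^2=2t\,d\cdot z^0+O(t^2)\ne0$. Also $\xi\odot\xi^{-1}\to\varepsilon\otimes\varepsilon\notin\cH_1$, so $\xi$ is admissible.

\textbf{Case 2: $d$ is a multiple of $\gamma\zeta$.} Now $d\zeta\in\RR\gamma$ shows that all $|\zeta_i|$ agree. We may assume $\zeta\in\cK$ and $d=\gamma\zeta$. Put $\xi_i=\zeta_iz_i$, where the values $z_i$, listed with multiplicities $\gamma_i$, are
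\[
9,\,9,\,-18,\,22,\,23,\dots\ \text{ on }\{\zeta_i=1\},\qquad
7,\,14,\,-21,\,22,\,23,\dots\ \text{ on }\{\zeta_i=-1\}.
\]
Both lists have length $(n+\gamma_0)/2\ge3$. We take $z_0=9$, and we give the indices $i\in\{1,2,3\}$ with $\zeta_i=-1$ values among $7,14,-21$.

The triples $(9,9,-18)$ and $(7,14,-21)$ have the same power sums of degrees $1,-1,-2$, namely $0,\frac16,\frac1{36}$. Thus $\xi\in\Sigma$ and $f_\zeta(\xi)=0$. Their sums of squares are $486$ and $686$, so $\sum d_i\xi_i^2\ne0$. The three defining equations have independent differentials, since a dependence would give a nonzero polynomial of degree at most three vanishing at all the $z_i$.

No three of the $|\xi_i|$ are equal. Finally, the functional defined by $(\xi_1+\xi_2)(\xi_1+\xi_3)$ annihilates $\cH_1$, and its value on $\xi\odot\xi^{-1}$ is
\[
\frac{(\xi_1+\xi_2)(\xi_1+\xi_3)(\xi_2+\xi_3)}{2\xi_1\xi_2\xi_3}\ne0 .
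\]
So $\xi$ is admissible.
\end{proof}

\subsection{Three-dimensional patches}

From now on, coordinates refer to $\RR^n$. A \textbf{patch} consists of two pieces of data. The first is a choice of orthonormal coordinates $x=(x',x_n)$ in which an open set of admissible points of $\Sigma$ is a graph $\xi(\theta)=(\theta,r(\theta))$, $\theta\in\RR^{n-1}$. The second is an injective affine map $(t,\tau)\mapsto\theta(t,\tau)$ into the domain of $r$, defined for $t$ in a compact interval and for small $\tau\in\RR^2$. The points of the patch are the covectors $\xi(\theta(t,\tau))$. The map
\[
Z(t,\omega)=\big(\omega,\ \omega\cdot\nabla r(\theta(t,0))\big),\qquad\omega\in\RR^{n-1},
\]
parametrizes the tangent hyperplanes of $\Sigma$ along the curve $\tau=0$.

\begin{prop}\label{patches}
There are finitely many disjoint patches, indexed by $a$, with the following properties.
\begin{enumerate}
\item $Z_a$ maps the product of the interior of its interval with an open cone diffeomorphically onto an open cone $\Gamma_a$. For $\zeta=Z_a(t,\omega)$ put $\beta_a(\zeta)=\Pi_L(\xi\otimes\xi)$, where $\xi=\xi(\theta(t,0))$.
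\item There are smooth maps $M_0(\zeta):L\to V\otimes\mathbb C$ and $M_a(\zeta):L\to\RR$ on $\RR^n\setminus\{0\}$, homogeneous of degrees $-1$ and $0$, with $M_a$ supported in $\Gamma_a$ and
\begin{equation}\label{multipliers}
iP_0(\zeta)M_0(\zeta)+\sum_a\beta_a(\zeta)M_a(\zeta)=\mathrm{Id}_L .
\end{equation}
\item There is $c_0>0$ such that all sums of two points of the patches, and all differences of two distinct points, belong to
\[
\cG=\{\zeta\ne0:\ |\nabla p_0(\zeta)|\ge c_0|\zeta|^{n-1}\}.
\]
\end{enumerate}
\end{prop}
\begin{proof}
Fix a unit vector $\zeta$. Repeated use of Proposition \ref{tangent} gives finitely many points $\xi$ such that the vectors $\Pi_L(\xi\otimes\xi)$ and the range of $P_0(\zeta)$ together span $L$.

Consider one such $\xi$. If $T_\xi\Sigma$ contained the subspace of $V$ on which three of the original coordinates vanish, the other $n-2$ numbers $|\xi_i|$ would be equal. So, by Proposition \ref{singular}, $\sing\cap T_\xi\Sigma$ lies in finitely many subspaces of codimension at least three in $T_\xi\Sigma$. For the lines $\RR\varepsilon$ this uses $n\ge5$. Choose a three-dimensional subspace $\Lambda\subset T_\xi\Sigma$ that meets $\sing$ only at $0$ and on which $df_\zeta\ne0$.

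Take a patch through $\xi$ tangent to $\Lambda$, with $df_\zeta\ne0$ in the $t$-direction. This condition says that $\partial_tZ_n\ne0$ at the preimage of $\zeta$, so (1) holds for a small patch and a small cone. The secant directions of a small patch are close to $\Lambda$, and its sums are close to $2\xi$. Hence (3) holds within this patch.

The spanning property persists on a conic neighbourhood of $\zeta$. Cover the sphere by finitely many such neighbourhoods, and dilate the resulting patches by rapidly increasing factors. Dilation does not change $Z_a$. A sum or difference of points from two different patches now has nearly the direction of the larger one, up to sign, which proves (3). A partition of unity gives (2).
\end{proof}

\section{Correction lemma}

\subsection{Reduction to a determined system}

Our unknown is $u=(y_1,\dots,y_N,b_1,\dots,b_{N'})\in\RR^s$. If $N'=N-1$, we fix $b_N=1$. We have
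\begin{equation}\label{taylor}
F(u+w)=F(u)+F'(u)w+\cB_u(w,w)+\sum\dot b_i\,d\dot y_i\otimes d\dot y_i,
\end{equation}
where $\cB_u$ is the symmetric complex bilinear form with
\[
\cB_u(w,w)=\sum\big(b_i\,d\dot y_i\otimes d\dot y_i+2\dot b_i\,dy_i\odot d\dot y_i\big).
\]

For a unit vector $\xi\in\RR^n\subset\RR^j$, the map
\[
z\longmapsto\big(z+(\sin(\xi\cdot z)-\xi\cdot z)\,\xi,\ 1-\cos(\xi\cdot z)\big)
\]
is an isometric immersion $\RR^j\to\RR^{j+1}$. Compose $N-n$ such maps, in the directions $\varepsilon^j$ with $j>N'$, and then an orthogonal transformation. This gives an isometric immersion $y^0:\RR^n\to\RR^N$ with
\[
y^0(x)=\iota x+\frac12\sum_{j>N'}\frac{(\varepsilon^j\cdot x)^2}{|\varepsilon^j|^2}\,\mathbf n_j+O(|x|^3).
\]
Here $\iota x$ has components $\varepsilon^j\cdot x$ for $j\le N'$, followed by $0$ if $N'<N$, and the $\mathbf n_j$ form an orthonormal basis of $(\iota\RR^n)^\perp$. The map $u^\eta(x)=(\eta^{-1}y^0(\eta x),1,\dots,1)$ satisfies $F(u^\eta)=I$.

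\begin{defi}
A \textbf{background of frequency $\kappa$} is a map $u:\RR^n\to\RR^s$ such that $\|u-u^\eta\|_{k_*}\le\eta^2$ on $\RR^n$ and the Fourier transform of $u-u^\eta$ is supported in $B_\kappa$.
\end{defi}

For the rest of this section, $\bar u$ is a background of frequency $\nu$. It is $k_*$-tame by Bernstein's inequality. Our constructions take place on a large ball whose radius depends only on the data of Section \ref{sec-algebra}.

Consider the maps $v$ and $H$ of \eqref{linearization} at $\bar u$. The kernel of $v$ consists of the vectors with $\dot b$ arbitrary and $\dot y=\eta^{-1}\sum c_j(\mathbf n_j+O(\eta))$. On this kernel
\[
H(w)=\sum_{j\le N'}\dot b_j\big(\varepsilon^j\otimes\varepsilon^j+O(\eta)\big)-2\sum_{j>N'}c_j\Big(\frac{\varepsilon^j\otimes\varepsilon^j}{|\varepsilon^j|^2}+O(\eta)\Big).
\]
So $H$ maps $\ker v$ isomorphically onto a space $\cH_x$ that is $O(\eta)$-close to $\cH$. Let $\Pi=\Pi(x)$ be the projection onto $L$ along $\cH_x$, and define $J(x):\Sym^2V\to\ker v$ by $HJ=1-\Pi$. The $\dot b$-part of $J$ is bounded. The $\dot y$-part of $\eta J$ is $J_0+O(\eta)$, where $J_0$ is constant and has kernel $L\oplus\cH_1$.

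For a one-form $v$, let $w_0v$ have components $\dot y_i=dy_i(F(\bar u)^{-1}v)$ and $\dot b=0$. Then $F'(\bar u)w_0v=2\Sym\nabla v+O(\eta)v$. Define the first-order operators
\[
P=\Pi F'(\bar u)w_0,\qquad \cE=w_0-JF'(\bar u)w_0 .
\]
The coefficients of $P-P_0$ are $O(\eta)$. Let $P(x,\xi)$ be the real principal symbol of $P$, put $p=\det P(x,\xi)$, and let $\cA=\cE\circ(\adj P)(x,\partial)$. Then
\begin{equation}\label{reduction}
F'(\bar u)Jf=f-\Pi f,\qquad F'(\bar u)\cE=P,\qquad F'(\bar u)\cA=Q .
\end{equation}
Here $Q$ has order $n$ and real scalar principal part $p(x,\partial)$. Its coefficients are tame and differ from those of $p_0(\partial)$ by $O(\eta)$.

\subsection{Waves and transport lemma}

Fix a patch. For $\theta$ near it, the method of characteristics solves
\[
p(x,\nabla\varphi_\theta)=0,\qquad \varphi_\theta(x',0)=x'\cdot\theta,
\]
with $\varphi_\theta=x\cdot\xi(\theta)+O(\eta)$. The solution is tame jointly in $(x,\theta)$, and the $O(\eta)$ estimate includes derivatives in $\theta$.

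Expand $Q\big(e^{i\mu\varphi_\theta}\sum_{j\le D_*}\mu^{-j}a_j\big)$ in powers of $\mu$. As the principal part of $Q$ is scalar, the successive coefficients give linear ordinary differential equations for the $a_j$ along the rays. We solve them from $x_n=0$, with $a_0=a^0(\theta)$ and $a_j=0$ for $j\ge1$ there. Define the \textbf{wave}
\[
W_\theta=\eta\mu^{-n}\cA\Big(e^{i\mu\varphi_\theta}\sum_{j\le D_*}\mu^{-j}a_j\Big)=e^{i\mu\varphi_\theta}\alpha(x,\theta).
\]
For $k_*$ large in terms of $D_*$, the amplitude $\alpha$ is tame and
\begin{equation}\label{wave error}
F'(\bar u)W_\theta=e^{i\mu\varphi_\theta}O_\nu(\lambda^{-D_*}).
\end{equation}
Up to $O(\eta)$, the $\dot y$-part of $\alpha$ is $-2i^nJ_0(\xi\odot\adj P_0(\xi)a^0)$, where $\xi=\xi(\theta)$. The range of $\adj P_0(\xi)$ is $\RR\xi^{-1}$, and $\xi\odot\xi^{-1}\in\cH\setminus\cH_1$. So, the patches being small, we can choose $a^0(\theta)$ smoothly to make this leading vector a unit vector.

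Now let $u$ be a second background, with
\begin{equation}\label{close}
u\text{ of frequency }\lambda,\qquad \|u-\bar u\|_0\le\lambda^{-m/9}\ \text{ on }\RR^n .
\end{equation}
Then $u-\bar u=O_\lambda(\lambda^{-m/9})$. We consider two kinds of phases, formed from points $\xi=\xi(\theta)$ and $\tilde\xi=\xi(\tilde\theta)$ of the same or different patches:
\begin{enumerate}
\item[(a)] $\Phi=\mu\varphi_\theta$, with $\zeta=\mu\xi$;
\item[(b)] $\Phi=\mu(\varphi_\theta\pm\varphi_{\tilde\theta})$, with $\zeta=\mu(\xi\pm\tilde\xi)$, provided $|\xi\pm\tilde\xi|\ge\lambda^{-0.36}$.
\end{enumerate}
In both cases $\zeta\in\cG$ and $\lambda^{1.04}\le|\zeta|\le C\mu$. Moreover $\Phi/|\zeta|$ is tame and equals $x\cdot\zeta/|\zeta|+O(\eta)$. For a difference within one patch, this follows by integrating $\partial_\theta\varphi$ from $\tilde\theta$ to $\theta$.

\begin{lemm}[transport lemma]\label{transport}
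Let $\lambda\le\kappa\le\lambda^{1.02}$, and let $f=O_\kappa(1)$ be a complex symmetric tensor field on $B_1$. Then there is $w$ with
\[
\|F'(u)w-e^{i\Phi}f\|_0\le\lambda^{-3m}\quad\text{on }B_1 .
\]
It satisfies $w=e^{i\Phi}O_{\kappa\lambda^\delta}(\lambda^D)$ in case (a), and $w=O_\mu(\lambda^D)$ in case (b).
\end{lemm}
\begin{proof}
Put $K_0=\kappa\lambda^\delta$ in case (a), and $K_0=\eta|\zeta|\ge\kappa\lambda^\delta$ in case (b).

\noindent\textbf{1. Plane waves on $\bar u$.} Let $K_0\le K\le c_1|\zeta|$, where $c_1$ is small in terms of $c_0$. Let $|\omega|\le K$, and let $f_0$ be a constant tensor with $|f_0|\le1$. With $\mathsf p=|\zeta|^{1-n}p$, solve
\[
\partial_t\Psi+\mathsf p(x,\nabla\Psi)=0,\qquad \Psi|_{t=0}=\Phi+\omega\cdot x,\qquad 0\le t\le T:=20/c_0 .
\]
After division by $|\zeta|$, this is an $O(\eta)$ perturbation of a problem with constant coefficients and linear data. So no caustics form, and $\Psi/|\zeta|$ is tame. The rays have velocity within $c_0/2$ of $\nabla p_0(\zeta/|\zeta|)$. Those starting in $B_4$ are therefore outside $B_4$ at time $T$.

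The difference $\Delta=\Psi-\Phi$ solves
\[
\partial_t\Delta+X\cdot\nabla\Delta=-\mathsf p(x,\nabla\Phi),\qquad
X=\int_0^1\partial_\xi\mathsf p(x,\nabla\Phi+\sigma\nabla\Delta)\,d\sigma,
\]
with initial value $\omega\cdot x$. The field $X$ is tame. The right side vanishes in case (a), and its gradient is at most $C\eta|\zeta|$ in case (b). Hence
\begin{equation}\label{drift}
|\nabla\Delta|\le C_1K,\qquad \nabla\Delta=O_\nu(K),
\end{equation}
where $C_1\ge1$ is independent of $\eta$ and $m$.

Put $\mathsf Q=(i|\zeta|)^{1-n}Q$. Then
\[
e^{-i\Psi}(\partial_t+\mathsf Q)(e^{i\Psi}a)=\big(\partial_t+\partial_\xi\mathsf p(x,\nabla\Psi)\cdot\nabla+c\big)a+\sum_{j=2}^n|\zeta|^{1-j}Q_ja,
\]
where $c$ is a tame matrix and the differential operator $Q_j$ maps $O_\nu(1)$ to $O_\nu(\nu^j)$. Solve the transport equation with initial value $\chi_2\Pi f_0$, and remove the last sum by successive corrections with zero initial value. Each correction gains a factor $\nu^2/|\zeta|\le\lambda^{-1/2}$. We obtain $a=O_\nu(1)$, supported on rays from $B_4$, for which the whole expression is negligible. Integrating in $t$ and using \eqref{reduction}, we see that
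\[
w_\omega=(i|\zeta|)^{1-n}\cA\int_0^Te^{i\Psi}a\,dt+e^{i(\Phi+\omega\cdot x)}Jf_0
\]
solves $F'(\bar u)w_\omega=e^{i(\Phi+\omega\cdot x)}f_0$ on $B_2$, up to a negligible error.

\noindent\textbf{2. Passing from $\bar u$ to $u$.} Put $K_j=(2C_1)^jK_0$. For small $\eta$ and large $\lambda$ we have $K_{40}\le c_1|\zeta|$. Suppose that $f_j$ is supported in $B_2$, that $\|f_j\|_0\le A_j:=C\lambda^{-jm/10}$, and that its Fourier transform has negligible $L^1$ norm outside $B_{K_j}$. For $j=0$ we take the extension $f^e$, which has these properties by Lemma \ref{smoothing}.

Superposing the solutions of step 1 over $|\omega|\le K_j$ gives $w_j=e^{i\Phi}O_{K_j}(\lambda^DA_j)$, with $F'(\bar u)w_j-e^{i\Phi}f_j$ negligible on $B_2$. Set
\[
f_{j+1}=\chi e^{-i\Phi}\big(F'(\bar u)-F'(u)\big)w_j .
\]
This is a superposition of terms $e^{i\Delta}O_\lambda(1)$, supported in $B_2$, with total mass at most $\lambda^{D-m/9}A_j\le A_{j+1}$. Consider its Fourier transform at $\omega'$ with $|\omega'|\ge K_{j+1}$. By \eqref{drift} the phase $\Delta-\omega'\cdot x$ has gradient of length at least $|\omega'|/2$, and each integration by parts gains a factor $\lambda/|\omega'|\le\lambda^{-\delta}$. So $f_{j+1}$ has the properties assumed of $f_j$.

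On $B_1$ we have $F'(u)w_j=e^{i\Phi}(f_j-f_{j+1})$ up to a negligible error. The sum $w=\sum_{j<40}w_j$ proves the lemma.
\end{proof}

\subsection{Correction of low frequencies}

Let $\lambda\le\kappa\le\lambda^{1.01}$. For $c\in L^2(\RR^{n-1})$ supported in $\{|\omega|\le2\kappa\}$, define the modulated wave
\[
W_\theta[c]=\int W_{\theta+\omega/\mu}\,c(\omega)\,d\omega .
\]
The relative phase
\begin{equation}\label{relative phase}
\psi(x,\theta,\omega):=\mu(\varphi_{\theta+\omega/\mu}-\varphi_\theta)=\omega\cdot\int_0^1(\partial_\theta\varphi)_{\theta+\sigma\omega/\mu}\,d\sigma
\end{equation}
is $O_\nu(\kappa)$. By \eqref{wave error} and \eqref{close}, for $m\ge9D_*$,
\begin{equation}\label{modulated}
W_\theta[c]=e^{i\mu\varphi_\theta}O_\kappa(\lambda^D\|c\|_{L^2}),\qquad
F'(u)W_\theta[c]=e^{i\mu\varphi_\theta}O_\kappa(\lambda^{D-D_*}\|c\|_{L^2}).
\end{equation}
Its interaction with the unmodulated wave defines the operator
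\begin{equation}\label{interaction}
T_\theta c:=\mu^{-2}\,\Pi\,\cB_{\bar u}\big(W_\theta[c],\overline{W_\theta}\big)=\int e^{i\psi(x,\theta,\omega)}\beta(x,\theta,\omega)\,c(\omega)\,d\omega .
\end{equation}
Our normalization of the waves gives $\beta=\Pi_L(\xi(\theta)\otimes\xi(\theta))+O(\eta)$.

\begin{lemm}[correction lemma]\label{correction}
For large $\lambda$ there are at most $\lambda^{1.1}$ points $\xi(\theta_j)$ of the patches, at mutual distance at least $\lambda^{-0.36}$, and weights $\pi_j>0$ with $\sum\pi_j\le C$. They depend only on $\bar u$ and $\lambda$, and have the following property.

Let $\kappa\in[\lambda,\lambda^{1.01}]$ be a power of $2$, and let $f\in L^2(B_1,L)$ have norm at most $A$. Then there are a complex one-form $v=O_\kappa(\lambda^DA)$ and functions $c_j$, supported in $\{|\omega|\le2\kappa\}$ with $\|c_j\|_{L^2}\le\lambda^DA$, such that
\[
\Big\|f-Pv-\sum_j\pi_jT_{\theta_j}c_j\Big\|_{L^2(B_1)}\le C\lambda^{-0.015}A+C\|(1-S_\kappa)f^e\|_{L^2}.
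\]
\end{lemm}
\begin{proof}
\textbf{1. A continuous family of waves.} Put $\vartheta=\chi_\kappa-\chi$. On the patch $a$ take $\theta=\theta(t,\tau)$ with $|\tau|\le\eta$, and write $\zeta=Z_a(t,\omega)$. For $\sigma\in L^2(\RR^n,L\otimes\mathbb C)$ define
\[
R_\theta\sigma(\omega)=(2\pi)^{-n}|\partial_t\zeta_n|\,\vartheta(\zeta)M_a(\zeta)\int e^{-i\psi(x,\theta,\omega)}\chi_2(x)\sigma(x)\,dx
\]
for $\omega$ in the cone of Proposition \ref{patches}(1), and $R_\theta\sigma(\omega)=0$ otherwise. Let $Y_a(t,\tau)=\chi T_\theta R_\theta$.

Since $|\partial_t\zeta_n|\,dt\,d\omega=d\zeta$, the operator $\int Y_a(t,\tau)\,dt$ has kernel
\[
(2\pi)^{-n}\chi(x)\chi_2(x^*)\int e^{i\psi(x,\zeta)-i\psi(x^*,\zeta)}\beta M_a\vartheta\,d\zeta .
\]
Use \eqref{relative phase}, $|\tau|\le\eta$ and $\kappa/\mu\le\eta$. Near the support of $M_a\vartheta$, the function $\psi-x\cdot\zeta$ is an $O(\eta)$ symbol of order one, and $\beta-\beta_a$ is an $O(\eta)$ symbol of order zero. After extending them by a cutoff, we can apply Lemma \ref{kuranishi}. It shows that $\int Y_a\,dt$ differs from $\chi\,(\beta_aM_a\vartheta)(-i\partial)\,\chi_2$ by an operator satisfying \eqref{small}.

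As $p_0\not\equiv0$, the Malgrange--Ehrenpreis theorem gives a fundamental solution $\mathcal F$ of $P_0$. Put
\[
R_0\sigma=(M_0\vartheta)(-i\partial)\chi_2\sigma+\mathcal F*(\chi_2S_1\chi_2\sigma).
\]
The first term has order $-1$ and the second has a smooth kernel. So $\chi(P-P_0)R_0$ also satisfies \eqref{small}.

Let $\mathcal T$ be the set of $\tau\in\ell\mathbb Z^2$ with $|\tau|\le\eta$. By \eqref{multipliers},
\begin{equation}\label{continuous}
\chi PR_0+\sum_a\frac1{|\mathcal T|}\sum_{\tau\in\mathcal T}\int Y_a(t,\tau)\,dt=\chi S_\kappa\chi_2+K,
\end{equation}
where $K$ satisfies \eqref{small}. For small $\eta$ we have $\|K\|\le\frac12$.

Take $\sigma=(1+K)^{-1}f^e$. It is supported in $B_2$, since $f^e$ and all functions in the range of $K$ are. On $B_1$, the operator \eqref{continuous} therefore sends $\sigma$ to $f-(1-S_\kappa)\sigma$. Writing $S_\kappa$ as an average of translations, we get $\|[S_\kappa,K]\|\le C/\kappa$ from \eqref{small}. The identity $(1+K)(1-S_\kappa)\sigma=(1-S_\kappa)f^e+[S_\kappa,K]\sigma$ then gives
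\begin{equation}\label{tail}
\|(1-S_\kappa)\sigma\|_{L^2}\le2\|(1-S_\kappa)f^e\|_{L^2}+CA/\kappa .
\end{equation}

\noindent\textbf{2. Bounds for one member of the family.} Fix $a$ and $\tau$. We claim that
\begin{equation}\label{Y bounds}
\|Y_a(t,\tau)\|+\Big\|\int Y_aY_a^*\,dt\Big\|+\Big\|\int Y_a^*Y_a\,dt\Big\|\le C\kappa,\qquad
\Big\|\int_EY_a\,dt\Big\|\le C
\end{equation}
for every measurable set $E$. Split the Jacobian evenly to write $Y_a=U_t\tilde U_t^*$. Both factors have the form
\[
c\longmapsto\int e^{i\psi}\,|\partial_t\zeta_n|^{1/2}\,b(x,\zeta)\,c(\omega)\,d\omega,
\]
where $b$ is a symbol of order zero, supported where $x\in B_4$, $\frac12\le|\zeta|\le4\kappa$ and $\zeta$ lies in a closed subcone of $\Gamma_a$.

For fixed $t$ and $x_n$, apply Lemma \ref{kuranishi} in the variables $(x',\omega)$. Since $|\partial_t\zeta_n|\le C\kappa$, integration in $x_n$ gives $\|U_t\|^2\le C\kappa$. The same lemma in the variables $(x,\zeta)$ gives $\|\int U_tU_t^*\,dt\|\le C$. Both bounds hold for $\tilde U_t$ as well. They imply \eqref{Y bounds}, the last inequality by Cauchy--Schwarz.

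\noindent\textbf{3. Selection of separated waves.} Divide the $t$-interval of the patch $a$ into equal intervals of length $\ell_a\in[\ell,2\ell]$. For each $a$ and each $\tau\in\mathcal T$, toss a fair coin to keep either the even or the odd intervals. In each kept interval choose $t$ uniformly at random. All choices are independent. Let $\theta_j$ be the resulting points $\theta(t,\tau)$, with weights $\pi_j=2\ell_a/|\mathcal T|\le C\ell^3$. There are at most $C\ell^{-3}$ points, and their mutual distances are at least $c\ell$.

The random operator $\mathcal Y=\sum\pi_j\chi T_{\theta_j}R_{\theta_j}$ has as its mean the sum over $a$ in \eqref{continuous}. All kernels involved are supported in $B_4\times B_4$ and have $C^1$ norm at most $\lambda^D$. Up to an error $\lambda^{-1}$ in norm, we may therefore compress them to step functions on a grid with $\lambda^D$ cells.

We apply Theorem \ref{bernstein} twice, using \eqref{Y bounds}. Given the coins, it applies to $\mathcal Y$ minus its conditional mean, with $R,\sigma^2\le C\ell^3\kappa\le C\lambda^{-0.04}$. It also applies to the conditional mean minus $\mathbb E\mathcal Y$, with $R,\sigma^2\le C\ell^2$. Hence
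\begin{equation}\label{sampling}
\|\mathcal Y-\mathbb E\mathcal Y\|\le\lambda^{-0.015}
\end{equation}
fails with probability at most $\lambda^D\exp(-c\lambda^{0.01})$. There are $O(\log\lambda)$ values of $\kappa$, so one choice of the points works for all of them.

Now take $v=R_0\sigma$ and $c_j=R_{\theta_j}\sigma$. The lemma follows from \eqref{continuous}, \eqref{tail} and \eqref{sampling}.
\end{proof}

We fix such a choice, write $W_j=W_{\theta_j}$ and $\varphi_j=\varphi_{\theta_j}$, and define the real tensor field
\begin{equation}\label{G}
G=G(\bar u,\lambda):=\mu^{-2}\sum_j\pi_j\,\cB_{\bar u}(W_j,\overline{W_j}).
\end{equation}
The exponentials cancel, so $G=O_\nu(1)$. If $\bar u=u^\eta$, every $C^k$ norm of $G$ is bounded independently of $\lambda$. Note that $G$ depends on neither $u$ nor $m$.

\section{Proof of the stage proposition and Theorem \ref{main}}

\subsection{One stage}

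\begin{prop}[Stage]\label{stage}
Let $m$ be large, and let $\lambda$ be large in terms of $m$. Let $\bar u$ be a background of frequency $\lambda^{1/4}$, and let $u$ satisfy \eqref{close}. Let $h$ be a real symmetric tensor field on $\RR^n$ with $\|h\|_0\le\lambda^{-D_*}$ and Fourier transform supported in $B_{2\lambda}$. Put $\rho=\lambda^{-m}$. Then there is a real $w=O_\mu(\lambda^D\rho^{1/2})$ on $B_1$ with
\[
\|F(u+w)-F(u)-\rho(G+h)\|_0\le\lambda^D\rho^{3/2}\quad\text{on }B_1 .
\]
\end{prop}
\begin{proof}
\textbf{1. Initial waves.} For complex fields $U_j$ and a real field $z$ on $B_1$, consider the residual
\[
\mathcal R=G+h-F'(u)z-\mu^{-2}\sum_j\pi_j\,\cB_u(U_j,\overline{U_j}).
\]
For $0\le k\le100m$ put $\kappa_k=\lambda^{1+(3k+1)\delta}\le\lambda^{1.004}$ and $A_k=\lambda^{-D_*/2-k/100}$. We shall arrange, by induction on $k$, that
\begin{equation}\label{inner}
\begin{gathered}
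U_j=W_j+e^{i\mu\varphi_j}O_{\kappa_k}(\lambda^{-D_*/3}),\qquad z=O_{\kappa_k}(1),\\
\|F'(u)U_j\|_0\le C\lambda^{-3m},\qquad \|\mathcal R\|_{L^2}\le A_k .
\end{gathered}
\end{equation}
By \eqref{wave error} and \eqref{close}, $F'(u)W_j=e^{i\mu\varphi_j}O_\lambda(\lambda^{D-D_*})$. Let $U_j$ be $W_j$ minus the solution given by case (a) of Lemma \ref{transport} for this right side, and let $z=0$. By \eqref{G} we have $\|\mathcal R\|_0\le\lambda^{D-D_*}$. So \eqref{inner} holds for $k=0$ if $D_*$ is large.

\noindent\textbf{2. Reduction of the residual.} Assume \eqref{inner}. The factors $e^{\pm i\mu\varphi_j}$ cancel in $\mathcal R$, so $\mathcal R=O_{\kappa_k}(\lambda^D)$. Let $\kappa$ be a power of $2$ in $[\kappa_k\lambda^\delta,2\kappa_k\lambda^\delta]$. By Lemma \ref{smoothing}, $\mathcal R=O_\kappa(\lambda^DA_k)$, and $(1-S_\kappa)(\Pi\mathcal R)^e$ is negligible. Apply Lemma \ref{correction} to $f=\Pi\mathcal R$, and set
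\[
\mathcal R'=\mu^{-2}\sum_j\pi_j\re\cB_{\bar u}\big(W_j[c_j],\overline{W_j}\big),\qquad
\dot z=\re\cE v+J(\mathcal R-\mathcal R').
\]
By \eqref{reduction} and \eqref{interaction},
\begin{equation}\label{leading}
\mathcal R-F'(\bar u)\dot z-\mathcal R'=\re\Big(\Pi\mathcal R-Pv-\sum_j\pi_jT_{\theta_j}c_j\Big),
\end{equation}
and this has $L^2$ norm at most $C\lambda^{-0.015}A_k$.

By \eqref{modulated} and Lemma \ref{transport}, there are fields
\[
\dot U_j=\tfrac12W_j[c_j]+e^{i\mu\varphi_j}O_{\kappa_{k+1}}(\lambda^{D-D_*}A_k),\qquad
\|F'(u)\dot U_j\|_0\le\lambda^{-3m}.
\]
Replace $U_j$ by $U_j+\dot U_j$, and $z$ by $z+\dot z$. The increments $\dot z$ and $e^{-i\mu\varphi_j}\dot U_j$ are $O_{\kappa_{k+1}}(\lambda^DA_k)$, so the first three conditions of \eqref{inner} persist.

The new residual is \eqref{leading} plus terms of two kinds. Those of the first kind contain $\dot U_j-\frac12W_j[c_j]$. Those of the second kind contain an increment multiplied by $u-\bar u$, by $U_j-W_j$, or by another increment. Together they are at most $\lambda^{D-D_*/3}A_k$. We now fix $D_*$ so large in terms of $D$ that this is at most $\lambda^{-1}A_k$. Then \eqref{inner} holds for $k+1$.

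At $k=100m$, Lemma \ref{smoothing} gives $\|\mathcal R\|_0\le\lambda^D\rho$.

\noindent\textbf{3. Cross terms.} Put $U=\sqrt2\,\mu^{-1}\sum_j\pi_j^{1/2}\re U_j$. The difference
\[
\cB_u(U,U)-\mu^{-2}\sum_j\pi_j\,\cB_u(U_j,\overline{U_j})
\]
is the real part of a sum of at most $\lambda^3$ terms $e^{i\mu(\varphi_j\pm\varphi_k)}O_{\lambda^{1.01}}(1)$, where $j\ne k$ if the sign is minus. All these phases are of type (b). Lemma \ref{transport} gives a real $z'=O_\mu(\lambda^D)$ such that $F'(u)z'$ cancels this difference up to $\lambda^{D-3m}$.

Finally set $w=\rho^{1/2}U+\rho(z+z')$. By \eqref{taylor},
\[
F(u+w)-F(u)=\rho^{1/2}F'(u)U+\rho\big(F'(u)(z+z')+\cB_u(U,U)\big)+O(\lambda^D\rho^{3/2}).
\]
The first term is at most $\lambda^{D-3m}$. The bracket equals $G+h$ up to $\lambda^D\rho$. This proves the proposition.
\end{proof}

\subsection{Induction on stages}

The numbers $D_*$, $k_*$ and $\eta$ are now fixed. Choose $m_0$ large in terms of $D$, $D_*$ and $k_*$. Let $m_q$ be integers with $m_q\le m_{q+1}\le m_q+1$, and put
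\[
\lambda_{q+1}=\lambda_q^{\sqrt2},\qquad \rho_q=\lambda_q^{-m_q}.
\]
Let $g$ be a smooth metric on $B_1$. We construct backgrounds $u_q$ of frequency $\lambda_q^{0.999}$, with $u_q=u^\eta$ for $q<0$. As $\lambda_{q-4}=\lambda_q^{1/4}$, we may use $u_{q-4}$ as the reference background $\bar u$ at stage $q$. Define
\[
G_q=G(u_{q-4},\lambda_q),\qquad E_q=g-F(u_q)-\rho_qG_q .
\]
The inductive hypotheses are $\|u_0-u^\eta\|_0\le\rho_0^{1/2}$ and
\begin{equation}\label{outer}
\|E_q\|_{C^0(B_1)}\le\rho_q\lambda_q^{-D_*-1},\qquad
\|u_{j+1}-u_j\|_{C^0(\RR^n)}\le\lambda_j^{D-m_j/2}\quad(0\le j<q).
\end{equation}
Summing at most four increments and using $\frac18>\frac19$, we get $\|u_q-u_{q-4}\|_0\le\lambda_q^{-m_q/9}$. This is \eqref{close}.

The field $G_{q+1}$ is already known at stage $q$, because it depends on $u_{q-3}$. So we can reserve it for the next stage by taking
\[
h=\rho_q^{-1}S_{\lambda_q}\big(E_q-\rho_{q+1}G_{q+1}\big)^e .
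\]
By \eqref{outer}, $\|h\|_0\le\lambda_q^{-D_*}$. The field being smoothed has $C^k$ norm at most $C_k(\|g\|_k+\lambda_q^{0.999k})$. With $k=3000m_q$, we see that the smoothing changes it by at most $\rho_q^2$. This holds once $\lambda_q$ exceeds a threshold depending only on $m_q$ and on a bound for $\|g\|_{3000m_q}$.

Let $w$ be given by Proposition \ref{stage}, and set
\[
u_{q+1}=u_q+S_\kappa w^e,\qquad \kappa=\tfrac12\lambda_{q+1}^{0.999}.
\]
Since $0.999\sqrt2>1.41$, Lemma \ref{smoothing} shows that this smoothing changes $w$ negligibly in $C^1(B_1)$. Therefore
\[
\|E_{q+1}\|_0\le\lambda_q^{D-3m_q/2}\le\lambda_q^{-\sqrt2(m_q+D_*+2)}\le\rho_{q+1}\lambda_{q+1}^{-D_*-1}.
\]
The middle inequality holds because $\sqrt2<\frac32$ and $m_0$ is large. The increment satisfies \eqref{outer}, and Bernstein's inequality gives
\begin{equation}\label{increments}
\|u_{q+1}-u_q\|_k\le C_k\lambda_q^{\sqrt2k+D-m_q/2}.
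\end{equation}
Summing \eqref{increments} for $k=k_*$, together with the corresponding bound for $u_0-u^\eta$, shows that $u_{q+1}$ is again a background when $\lambda_0$ is large.

So the induction continues as long as $\lambda_q$ exceeds a threshold determined by $m_q$ and $\|g\|_{3000m_q}$. Suppose that this holds for $q=0$. We increase $m_q$ by one whenever $\lambda_{q+1}$ has passed the next threshold. Then $m_q\to\infty$, and by \eqref{increments} the sequence $u_q$ converges in every $C^k$. Its limit $u$ is smooth, satisfies $F(u)=g$ on $B_1$, and has $|b_i-1|\le\eta^2$.

\subsection{Conclusion}

It remains to start the induction and to prove the lower bound.

Let $g^*$ be a smooth metric near $0\in\RR^n$, in coordinates with $g^*(0)=I$. Put $k=3000m_0$. The field $G_0=G(u^\eta,\lambda_0)$ is bounded in every $C^j$, independently of $\lambda_0$.

The operator $P$ attached to $u^\eta$ has a noncharacteristic direction at $0$. Solving for Taylor coefficients successively, we find a polynomial $v$, with coefficients bounded independently of $\lambda_0$, such that $Pv+\Pi G_0=O(|x|^{k+1})$. Put $\dot u=\chi(\cE v-JG_0)$. By \eqref{reduction}, the field
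\[
f:=F'(u^\eta)\dot u+G_0
\]
is $O(|x|^{k+1})$ on $B_1$. Both $\dot u$ and $f$ are bounded in every $C^j$. For small $r>0$ define
\[
u_0=u^\eta+\rho_0S_{\sqrt{\lambda_0}}\,\dot u,\qquad
g(x)=g^*(rx)+\rho_0\big(1-\chi_r(x)\big)f(x).
\]
Because $f$ vanishes to order $k+1$, the field $\chi_rf$ is bounded in $C^k$ uniformly in $r$. Hence $\|g-I\|_k\le1$ for large $\lambda_0$ and small $r$, and the threshold for $\lambda_0$ does not depend on $r$. Moreover
\[
E_0=g^*(rx)-I-\rho_0\chi_rf+O(\rho_0^2).
\]
Fix $\lambda_0$ large, and then take $r$ so small that \eqref{outer} holds for $q=0$.

The induction gives a smooth $u=(y,b)$ with $F(u)=g$ on $B_1$. On $B_r$ we have $g(x)=g^*(rx)$. So the functions $\sqrt{b_i(x/r)}$ and $ry_i(x/r)$ solve \eqref{dagger} for $g^*$ near the origin, with $\lceil s/2\rceil$ terms and positive coefficients.

Conversely, suppose $2N<s$. The $k$-jet of the right side of \eqref{dagger} at a point is a polynomial function of the $(k+1)$-jets of the $2N$ functions $a_i,y_i$. For large $k$,
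\[
2N\binom{n+k+1}{n}<s\binom{n+k}{n},
\]
so the $k$-jets that arise in this way form a set of measure zero. A metric whose $k$-jet lies outside this set has no decomposition \eqref{dagger} with $N$ terms near that point. This completes the proof of Theorem \ref{main}. \qed

\begin{thebibliography}{99}

\bibitem{ALP} J.~F. Adams, P.~D. Lax, and R.~S. Phillips. On matrices whose real linear combinations are nonsingular. \textit{Proc. Amer. Math. Soc.}, 16:318--322, 1965.

\bibitem{BGY} R.~L. Bryant, P.~A. Griffiths, and D.~Yang. Characteristics and existence of isometric embeddings. \textit{Duke Math. J.}, 50:893--994, 1983.

\bibitem{CDS} S.~Conti, C.~De~Lellis, and L.~Sz\'ekelyhidi, Jr. $h$-principle and rigidity for $C^{1,\alpha}$ isometric embeddings. In \textit{Nonlinear Partial Differential Equations}, Abel Symp. 7, pages 83--116. Springer, 2012.

\bibitem{Coron} J.-M. Coron. \textit{Control and Nonlinearity}. American Mathematical Society, 2007.

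\bibitem{DY} D.~M. DeTurck and D.~Yang. Existence of elastic deformations with prescribed principal strains and triply orthogonal systems. \textit{Duke Math. J.}, 51:243--260, 1984.

\bibitem{GM} P.~Gauduchon and A.~Moroianu. Non-existence of orthogonal coordinates on the complex and quaternionic projective spaces. arXiv:1907.05882, 2019.

\bibitem{GY} J.~Goodman and D.~Yang. Local solvability of nonlinear partial differential equations of real principal type. Unpublished manuscript, 1988.

\bibitem{Gromov} M.~Gromov. Geometric, algebraic, and analytic descendants of Nash isometric embedding theorems. \textit{Bull. Amer. Math. Soc.}, 54:173--245, 2017.

\bibitem{HK} Q.~Han and M.~Khuri. The linearized system for isometric embeddings and its characteristic variety. \textit{Adv. Math.}, 230:263--293, 2012.

\bibitem{Hormander} L.~H\"ormander. \textit{The Analysis of Linear Partial Differential Operators III}. Springer, 1985.

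\bibitem{Kallen} A.~K\"all\'en. Isometric embedding of a smooth compact manifold with a metric of low regularity. \textit{Ark. Mat.}, 16:29--50, 1978.

\bibitem{Long} Z.~Long. Smooth local isometric embeddings in dimension four. arXiv:2611.10598, 2026.

\bibitem{NM} G.~Nakamura and Y.~Maeda. Local smooth isometric embeddings of low-dimensional Riemannian manifolds into Euclidean spaces. \textit{Trans. Amer. Math. Soc.}, 313:1--51, 1989.

\bibitem{Nash54} J.~Nash. $C^1$ isometric imbeddings. \textit{Ann. of Math.}, 60:383--396, 1954.

\bibitem{Nash56} J.~Nash. The imbedding problem for Riemannian manifolds. \textit{Ann. of Math.}, 63:20--63, 1956.

\bibitem{Seeley} R.~T. Seeley. Extension of $C^\infty$ functions defined in a half space. \textit{Proc. Amer. Math. Soc.}, 15:625--626, 1964.

\bibitem{SZ} Z.~Su and W.~Zhang. A decomposition lemma in convex integration via classical algebraic geometry. arXiv preprint, 2025.

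\bibitem{Tropp} J.~A. Tropp. User-friendly tail bounds for sums of random matrices. \textit{Found. Comput. Math.}, 12:389--434, 2012.

\bibitem{Wang} Wang. Smooth local isometric and conformal embeddings in optimal dimension. Preprint, hexagon:2610.00378, 2026; as cited in \cite{Long}.

\end{thebibliography}

\end{document}
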